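\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IK}{\mathbb K}
\newcommand{\KH}{\mathbb{KH}}
\newcommand{\IF}{\mathbb F}
\newcommand{\calc}{\mathcal C}
\newcommand{\calg}{\mathcal G}
\newcommand{\calh}{\mathcal H}
\newcommand{\calo}{\mathcal O}
\newcommand{\calr}{\mathcal R}
\newcommand{\Cyc}{\mathit{Cyc}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cofib}{\operatorname{cofib}}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
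\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the Farrell--Jones Conjecture for foliated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Farrell--Jones isomorphism in algebraic $K$-theory from closed manifolds of negative curvature to all compact foliated spaces of finite dimension whose leaves have nonpositive sectional curvature. No condition is imposed on the holonomy. The coefficients form an arbitrary sheaf of rings, and all degrees are covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The algebraic $K$-theory of an aspherical manifold is expected to be a homology theory, up to correction terms carried by closed loops. Bartels and Reich \cite[Theorem~1.4]{BR} confirmed this for closed manifolds of strictly negative curvature, over every ring and in every degree. This paper treats the same problem for the leaves of a foliation.

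By a \emph{foliated space} we mean a compact metrizable space $M$ of finite covering dimension, foliated by smooth leaves of dimension $d\ge 1$ in the sense of \cite[Chapter~11]{CC}. Foliated closed manifolds are examples. Let $\calo$ be a sheaf of associative unital rings on $M$. We write $\Loc(M)$ for the $\infty$-category of complexes of $\calo$-modules whose cohomology sheaves are locally constant on each leaf. This category need not be compactly generated. It is dualizable, however, and so it has a non-connective $K$-theory spectrum $\IK(M)$ by the work of Efimov \cite{Ef}. Suppose that $M$ is a single aspherical leaf with fundamental group $\Gamma$ and that $\calo$ is a constant ring $R$. Then $\Loc(M)$ is the derived category of $R\Gamma$, and $\pi_n\IK(M)=K_n(R\Gamma)$.

In general the role of $\Gamma$ is taken by the fundamental groupoid $\calg$ of the leaves, restricted to a complete transversal. For $\calo=R$ and aspherical leaves there is an assembly map
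\[
A\colon H(\calg;\IK(R))\to \IK(M),
\]
whose source is the homology of the \'etale groupoid $\calg$ in the sense of \cite{CM}, with coefficients in the spectrum $\IK(R)$. Our main result has the following consequence.

\begin{corollary}\label{cor:homology}
Let $M$ be a foliated space with a leafwise Riemannian metric of nonpositive sectional curvature, and let $R$ be any ring.
\begin{enumerate}
\item If no leaf contains a closed geodesic, then $A$ is an equivalence.
\item The corresponding map $H(\calg;\KH(R))\to\KH(M)$ in homotopy $K$-theory is always an equivalence.
\end{enumerate}
\end{corollary}

The hypothesis in (1) cannot be dropped. Already for the circle, $A$ misses the Nil-terms of the Bass--Heller--Swan formula. To account for such terms we need a substitute for a family of subgroups.

A \emph{leafwise covering} of $M$ is a local homeomorphism $Q\to M$ which over each foliation chart $B\times T_0$ has the form $B\times Q'\to B\times T_0$, for a local homeomorphism $Q'\to T_0$. The space $Q$ may fail to be Hausdorff. Its fibre powers $Q^{k+1}=Q\times_M\dots\times_M Q$ are again leafwise coverings and form a simplicial space over $M$. This gives an assembly map
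\[
A_Q\colon \colim_{[k]\in\Delta^{\rm op}}\IK(Q^{k+1})\to\IK(M).
\]
There is a surjective leafwise covering $Q_{\Cyc}$ whose leaves have cyclic fundamental groups and to which every loop in a leaf has a closed lift, see~\ref{sub:coverings}. For a single aspherical leaf, $A_{Q_{\Cyc}}$ is the Farrell--Jones assembly map for the family of cyclic subgroups. The natural extension of the Farrell--Jones Conjecture to foliations therefore reads as follows.

\begin{conjecture}\label{conj}
For every foliated space with aspherical leaves and every sheaf of rings, $A_{Q_{\Cyc}}$ is an equivalence.
\end{conjecture}

We prove it in nonpositive curvature, in a sharper form which involves only closed geodesics.

\begin{theorem}\label{main}
Let $M$ be a foliated space with a leafwise Riemannian metric of nonpositive sectional curvature, and let $\calo$ be any sheaf of rings on $M$. Let $Q\to M$ be a surjective leafwise covering to which every closed geodesic in a leaf has a closed lift. Then $A_Q$ is an equivalence. In particular, Conjecture~\ref{conj} holds for $M$.
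\end{theorem}

The theorem applies, for instance, to every foliated space with oriented $2$-dimensional leaves and no invariant transverse measure, since these carry leafwise hyperbolic metrics \cite{Ca}. The proof allows base change to any space over $M$ of the kind defined in~\ref{sub:Mspaces}. Base change to a leaf gives a statement about group rings.

\begin{corollary}\label{cor:leaf}
Let $\Gamma$ be the fundamental group of any leaf, compact or not, of a foliated space with nonpositively curved leaves. For every ring $R$ and every $n\in\IZ$ the assembly map
\[
H_n^{\Gamma}(E\Gamma(\Cyc);\IK^{-\infty}_R)\to K_n(R\Gamma)
\]
is an isomorphism.
\end{corollary}

The theorem of Bartels and Reich is the case in which $M$ has one leaf and the curvature is negative. That theorem has since been extended to hyperbolic groups \cite{BLR}, to CAT(0)-groups \cite{BL,We}, and to coefficients in $\infty$-categories \cite{BKW}; see \cite{Lue} for a survey. Thus Theorem~\ref{main} is known when $M$ is a single closed leaf. What is new is the passage to foliations, which in general come with no group to which those results could be applied. For totally disconnected transversals, a conjecture in the spirit of Corollary~\ref{cor:homology} was formulated by X.~Li in terms of Steinberg algebras, see the introduction of \cite{ACM}. The analogous problem for $C^*$-algebras goes back to Connes \cite{Co}; compare \cite{Tu}.

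The proof has three steps.
\begin{enumerate}
\item[(I)] Cover the leafwise unit tangent bundle by a bounded number of open sets which are long in the direction of the geodesic flow and which lift to $Q$.
\item[(II)] Transfer from $M$ to a disc bundle of large radius, and use (I) to construct almost invariant functions on this bundle.
\item[(III)] Prove a control theorem which deduces from such functions that $A_Q$ is an equivalence.
\end{enumerate}
There are two difficulties. First, in nonpositive curvature the transfer does not come from a foliation of the disc bundle. For groups this is handled by homotopy coherent actions. We only lift finitely many vector fields, and we work with complexes that are constant along their flows. No relation between these flows is needed. Second, our categories are not given by modules over a space with controlled morphisms. In place of controlled algebra we compactify a sequence of disc bundles so that the almost invariant functions become invariant at infinity. There the usual localization sequences apply.

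We do not prove Conjecture~\ref{conj} without a curvature hypothesis. Nor do we show that $A$ is an equivalence for regular rings in the presence of closed geodesics.

\subsection{Sources of the method}
The three steps follow the program of Farrell and Jones \cite{FJ1}. Step~(II) is an infinitesimal form of their focal transfer \cite{FJ2} and of the homotopy actions on large balls in \cite{BL}. Long and thin covers originate in \cite{FJ1,BLRcov}, and our construction adapts the arguments of \cite{KR,Ba}. The use of a sequence with control tending to zero comes from \cite{BLR,BKW}. Mayer--Vietoris arguments over almost invariant covers of groupoids appear in \cite{GWY}. The idea that dualizable categories can replace controlled algebra is due to Bartels, Efimov and Nikolaus, compare \cite{KNP}.

\section{Preliminaries}

\subsection{Conventions and notation}

\subsubsection{The functor $\IK$}
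Categories are $\infty$-categories. A presentable stable category is \emph{dualizable} if it is a retract, by colimit-preserving functors, of a compactly generated one. A colimit-preserving functor is \emph{strongly continuous} if its right adjoint preserves colimits. We use the following results of \cite{Ef}; see also \cite{KNP}.
\begin{enumerate}
\item[(K1)] Non-connective $K$-theory extends, via $\calc\mapsto\Ind\calc$, to a functor $\IK$ on dualizable categories and strongly continuous functors. It sends a fully faithful functor followed by its quotient functor to a cofibre sequence. It commutes with filtered colimits, formed in presentable categories, and hence with direct sums.
\item[(K2)] A presentable stable category is dualizable if it is generated by colimits of sequences of compact morphisms.
\item[(K3)] If $X$ is locally compact Hausdorff, the category of sheaves on $X$ with values in the derived category of $R$ has $K$-theory $\Gamma_c(X;\IK(R))$.
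\end{enumerate}
All our categories and functors are $\IZ$-linear. Homotopy $K$-theory is defined by $\KH(\calc)=\colim_{\Delta^{\rm op}}\IK(\calc\otimes\IZ[\Delta^\bullet])$, and it satisfies the analogues of (K1) and (K3). The letter $\IF$ stands for either $\IK$ or $\KH$. Theorem~\ref{main} will be proved for both.

\subsubsection{Foliated spaces}
Metrics and vector fields on $M$ are smooth along the leaves, with all leafwise derivatives continuous on $M$. Let $TF$ be the leafwise tangent bundle. Fix leafwise vector fields $X_1,\dots,X_r$ of norm at most $1$ which span $TF$ at each point. Since $M$ is compact, the leaves are complete and the $X_j$ generate continuous flows $\Phi^1,\dots,\Phi^r$ on $M$.

\subsubsection{Leafwise coverings}\label{sub:coverings}
Paths in leaves lift uniquely to a leafwise covering, and the lifts depend continuously on parameters. In particular the flows $\Phi^j$ lift.

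Let $T$ be the disjoint union of the transversals of finitely many foliation charts which cover $M$. Let $Q_0$ be the space of leafwise homotopy classes of paths starting in $T$. The end point map makes it a surjective leafwise covering. The classes which also end in $T$ form the \'etale groupoid $\calg=Q_0\times_M T$. In nonpositive curvature each class contains a unique geodesic, so $Q_0$ is the total space of the vector bundle $T\times_M TF$ over $T$. For $V\subset T$ let $Q_0|V$ consist of the paths starting in $V$.

Let $B\subset\calg$ be an open bisection, that is, an open set on which source and range are injective. Let $B^0$ be the union of its source and range. Then $\calh_B=\bigcup_{n\in\IZ}B^n$ is an open subgroupoid with unit space $B^0$, and its isotropy groups are cyclic. Put
\[
Q_B=(Q_0|B^0)/\calh_B,\qquad Q_{\Cyc}=\coprod_B Q_B .
\]
These are leafwise coverings. The fundamental groups of the leaves of $Q_B$ are the isotropy groups of $\calh_B$. Every loop in a leaf is freely homotopic to an element of some $B$, so it has a closed lift to $Q_{\Cyc}$. Note that $Q_T=Q_0$.

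\subsubsection{$M$-spaces and horizontal complexes}\label{sub:Mspaces}
An \emph{$M$-space} is a space $Y$ with $r$ continuous flows $\Phi^1,\dots,\Phi^r$ and a continuous map to $M$ which commutes with the flows. We require $Y$ to be covered by open subsets which are locally compact, separable, metrizable and finite-dimensional. The flows need not satisfy any of the relations that hold in $M$. A subset is \emph{invariant} if all the flows preserve it. Leafwise coverings are $M$-spaces, and so is a leaf with its manifold topology. The class is closed under fibre products over $M$ and under passage to invariant open or closed subsets.

For an open subset $U$ of an $M$-space, let $\Sh(U)$ be the derived category of modules over the inverse image of $\calo$. A complex in $\Sh(U)$ is \emph{horizontal} if its cohomology sheaves become locally constant when pulled back along each orbit segment $t\mapsto\Phi^j_t(y)$ contained in $U$. The horizontal complexes form a dualizable category $\Loc(U)$, which for leafwise coverings is the category used in the introduction (Lemmas~\ref{lem:dualizable} and~\ref{lem:leafwise}). We write $\IF(U)=\IF(\Loc(U))$.

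\subsection{Assembly as a descent map}
A local homeomorphism over $M$ is \emph{admissible} if it commutes with the flows along orbit segments. Restriction along an admissible map preserves horizontal complexes, limits and colimits. Its left adjoint is therefore strongly continuous, and this makes $\IF$ a covariant functor for admissible maps. For a leafwise covering $Q$ put
\[
E_Q(U)=\cofib\Bigl(\colim_{[k]\in\Delta^{\rm op}}\IF(U\times_MQ^{k+1})\to\IF(U)\Bigr).
\]
Thus $A_Q$ is an equivalence if and only if $E_Q(M)=0$.

Given open sets $U_1,\dots,U_N$ we write $U_\sigma=\bigcap_{i\in\sigma}U_i$. The symbol $\colim_\sigma$ refers to the poset of nonempty subsets $\sigma\subset\{1,\dots,N\}$ under reverse inclusion. The next proposition is proved in the Appendix.

\begin{proposition}\label{formal}
Let $Z$ be an $M$-space and let $U\subset Z$ be open.
\begin{enumerate}
\item\label{f:sum} $E_Q$ sends disjoint unions to direct sums and directed unions of open subsets to colimits.
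\item\label{f:proper} A proper map $f\colon Z'\to Z$ of $M$-spaces induces $f^*\colon E_Q(U)\to E_Q(f^{-1}U)$, naturally in $U$ and compatibly with composition.
\item\label{f:loc} If $W\subset Z$ is open and invariant with complement $C$, then
\[
E_Q(U\cap W)\to E_Q(U)\to E_Q(U\cap C)
\]
is a cofibre sequence, naturally in $U$.
\item\label{f:mv} If $U_1,\dots,U_N$ are invariant open sets covering $Z$, then $\colim_\sigma E_Q(U_\sigma)\to E_Q(Z)$ is an equivalence.
\item\label{f:lift} If $U\to M$ has a continuous lift to $Q$, then $E_Q(U)=0$.
\item\label{f:disc} If a map $p\colon Z'\to Z$ of $M$-spaces is a bundle of closed discs, then $p^*\colon E_Q(Z)\to E_Q(Z')$ is split injective.
\end{enumerate}
\end{proposition}

\section{Outline of the proof}

The geometry enters the $K$-theory through the following notion.

\begin{definition}\label{def:transfer}
An \emph{$(N,\epsilon)$-transfer bundle} for $Q$ is an $M$-space $p\colon D\to M$ which is a bundle of closed $d$-discs, together with continuous functions $\varphi_1,\dots,\varphi_N\colon D\to[0,1]$ such that
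\begin{enumerate}
\item[(a)] $\max_i\varphi_i\ge 1/2$ everywhere;
\item[(b)] $|\varphi_i(\Phi^j_tz)-\varphi_i(z)|\le\epsilon$ for all $i$, $j$, $z$ and $|t|\le1$;
\item[(c)] the restriction of $p$ to each set $\{\varphi_i>0\}$ lifts to $Q$.
\end{enumerate}
\end{definition}

In Section~\ref{sec:flow} we construct similar functions for the geodesic flow. From them we obtain, in Theorem~\ref{thm:transfer}, an integer $N$ and $(N,\epsilon)$-transfer bundles for all $\epsilon>0$. This is the only step in the proof of Theorem~\ref{main} that uses the curvature. The Foliated Control Theorem~\ref{fct} then shows that $E_Q(Y)=0$ for every $M$-space $Y$. Theorem~\ref{main} is the case $Y=M$.

For $Y=M$ the proof of Theorem~\ref{fct} is summarized by the diagram
\[
\xymatrix{
& \bigoplus_n E_Q(D_n)\ \oplus\ \colim_\sigma E_Q(U_\sigma)\ar[d]^{(3)} & \\
E_Q(M)\ar[r]^{(1)} & E_Q(\widehat D)\ar[r]^{(2)} & E_Q(D_n).
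}
\]
Here $D_n$ is an $(N,1/n)$-transfer bundle, $\widehat D$ is a compactification of $\coprod_nD_n$, and $U_i\subset\widehat D$ is the set where $\varphi_i>0$. The composite of (1) and (2) is split injective for each $n$. The map (3) is an equivalence, because the $U_i$ are invariant at infinity. By (c), the map (2) kills the second summand. Hence every homotopy class in $E_Q(M)$ is killed by a split injection once $n$ is large.

\section{Long and thin covers for the geodesic flow}\label{sec:flow}

Let $\pi\colon S\to M$ be the leafwise unit tangent bundle, let $g^t$ be the geodesic flow on $S$, and put $k=\dim S<\infty$. In this section $Q$ is a surjective leafwise covering to which every closed geodesic has a closed lift.

\begin{theorem}\label{thm:cover}
For every $\epsilon>0$ there are continuous functions $f_i\colon S\to[0,1]$, $1\le i\le 11(k+1)$, such that $\max_if_i=1$, such that $|f_i(g^tv)-f_i(v)|\le\epsilon|t|$ for all $v$ and $t$, and such that $\pi$ lifts to $Q$ over each set $\{f_i>0\}$.
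\end{theorem}

\subsection{Geometric preparations}

\begin{lemma}\label{lem:segment}
Every compact orbit segment of the geodesic flow has an open neighbourhood over which $\pi$ lifts to $Q$.
\end{lemma}

\begin{proof}
The segment is an arc or a closed orbit. In the first case $\pi$ lifts over it because $Q$ is surjective and paths lift. In the second case it lifts by hypothesis. Lifts of $\pi$ are sections of a sheaf on $S$, and a section over a closed subset of a metrizable space extends to a neighbourhood \cite[II.3.3.1]{Go}.
\end{proof}

The geodesic flow is generated by a nowhere vanishing vector field. So it has local cross-sections, given in a chart by a transverse hyperplane times the transversal. Let $\Sigma$ be a disjoint union of finitely many of them, and let $\iota\colon\Sigma\to S$ be the obvious map. Then $\Sigma$ is locally compact, separable and metrizable, and $\dim\Sigma\le k$. The map
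\[
\Psi\colon\Sigma\times\IR\to S,\qquad\Psi(a,t)=g^t\iota(a)
\]
is a local homeomorphism. By compactness of $S$ we can arrange that $\Psi(\Sigma_0\times(-1,1))=S$ for a compact set $\Sigma_0\subset\Sigma$. Put
\[
\calr=\{(a,t,b)\in\Sigma\times\IR\times\Sigma\mid g^t\iota(a)=\iota(b)\}.
\]
This space is locally compact and second countable, and both projections to $\Sigma$ are local homeomorphisms. It defines an equivalence relation on $\Sigma$, which is the union of the graphs of countably many homeomorphisms between open subsets. A union of equivalence classes is called \emph{saturated}.

\begin{lemma}\label{lem:decomp}
There are saturated subspaces $Z_0,\dots,Z_k$ of dimension at most $0$ whose union is $\Sigma$.
\end{lemma}

\begin{proof}
Let $X\subset\Sigma$ be saturated with $\dim X\le l$, where $l\ge0$. Choose a countable base of $X$ whose members have boundaries of dimension at most $l-1$. Let $X'$ be the saturation of the union of these boundaries. It is a countable union of $F_\sigma$-subsets of $X$ of dimension at most $l-1$. Hence $\dim X'\le l-1$ by the sum theorem \cite[1.5.3]{En}. The saturated set $X\setminus X'$ has a base of open and closed sets. Start with $X=\Sigma$ and iterate.
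\end{proof}

\subsection{Separated families}

\begin{lemma}\label{lem:separated}
Let $Z\subset\Sigma$ be saturated with $\dim Z\le0$, and let $m>0$. There are finitely many open sets $O_j\subset\Sigma$ such that
\begin{enumerate}
\item $\pi$ lifts to $Q$ over $\Psi(O_j\times(-2m,2m))$;
\item $g^t\iota(O_i)\cap\iota(O_j)=\emptyset$ for $i\ne j$ and $|t|\le m$;
\item $\iota(Z\cap\Sigma_0)\subset\bigcup_j\Psi(O_j\times(-m-1,m+1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an open set $O\subset\Sigma$ \emph{adapted} if $\overline O\cap Z\subset O$. Finite unions of adapted sets are adapted. Since $\dim Z\le0$, every point of $\Sigma$ has arbitrarily small adapted neighbourhoods \cite[1.2.12]{En}. The same applies to $\calr$ and its subspace
\[
\widetilde Z=\{(a,t,b)\mid a\in Z\}=\{(a,t,b)\mid b\in Z\},
\]
which is locally homeomorphic to $Z$.

By Lemma~\ref{lem:segment} we can cover $\Sigma_0$ by finitely many relatively compact adapted sets $V_j$ which satisfy (1). The triples $(a,t,b)\in\calr$ with $a,b\in\bigcup_j\overline V_j$ and $|t|\le m$ form a compact set. Choose a relatively compact adapted neighbourhood $P$ of this set on which $|t|<m+1$. For an open set $O\subset\Sigma$ define the open set
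\[
P\cdot O=\{b\mid (a,t,b)\in P\text{ for some }a\in O\text{ and some }t\}.
\]
If $O$ is adapted, so is $P\cdot O$. Indeed, let $b\in Z$ lie in its closure. Compactness of $\overline P$ gives $(a,t,b)\in\overline P$ with $a\in\overline O$. This triple lies in $\widetilde Z$, so it belongs to $P$, and $a\in\overline O\cap Z\subset O$.

Now define inductively
\[
N_j=P\cdot(O_1\cup\dots\cup O_{j-1}),\qquad O_j=V_j\setminus\overline{N_j}.
\]
Suppose that $O_1,\dots,O_{j-1}$ are adapted. Then so is $N_j$. A point of $\overline{O_j}\cap Z$ lies in $V_j$ and not in the open set $N_j$, hence not in $\overline{N_j}$. So $O_j$ is adapted as well.

Property (1) is inherited from $V_j$. Property (2) holds for $i<j$ because $O_j$ misses $P\cdot O_i$, and it is symmetric in $i$ and $j$. Finally, a point of $Z\cap V_j$ lies in $O_j$ or in $\overline{N_j}\cap Z\subset N_j$. This gives (3).
\end{proof}

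\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Choose $m\ge 8$ with $4/m\le\epsilon$. Apply Lemma~\ref{lem:separated} to each $Z_l$ from Lemma~\ref{lem:decomp}, and call the resulting sets $O^l_j$. For $0\le l\le k$ and integers $|c|\le5$ put
\[
W_{l,c}=\bigcup_j\Psi\bigl(O^l_j\times(\tfrac{cm}4-\tfrac m2,\ \tfrac{cm}4+\tfrac m2)\bigr).
\]
By (2) this is a disjoint union of open sets. By (1), therefore, $\pi$ lifts to $Q$ over $W_{l,c}$.

By (3), every $v\in S$ has the form $\Psi(a,t)$ with $a\in O^l_j$ and $|t|<m+2\le 5m/4$. Choose $c$ with $|t-cm/4|\le m/8$. Then $g^sv\in W_{l,c}$ for all $|s|\le m/4$. Enumerate the $11(k+1)$ sets $W_{l,c}$ as $W_i$. We have shown that the open sets
\[
W_i'=\{v\mid g^sv\in W_i\text{ for all }|s|\le m/4\}
\]
cover $S$. Choose continuous functions $e_i\colon S\to[0,1]$ which vanish outside $W'_i$ and satisfy $\max_ie_i=1$. Set
\[
f_i(v)=\max_{s\in\IR}\ \max\{0,1-4|s|/m\}\cdot e_i(g^sv).
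\]
This function is continuous and $(4/m)$-Lipschitz along the flow. It vanishes outside $W_i$, and $e_i\le f_i\le1$.
\end{proof}

\section{The transfer}

In this section the leaves have nonpositive sectional curvature, and $Q$ is as in Theorem~\ref{main}.

\begin{theorem}\label{thm:transfer}
There is an integer $N$ such that an $(N,\epsilon)$-transfer bundle for $Q$ exists for every $\epsilon>0$.
\end{theorem}

\subsection{Lifting the flows}
A vector $u\in TF$ determines a geodesic from its foot point $x=p(u)$ to $y=\exp(u)$, of length $\rho=|u|$. For $u\ne0$ let $w=u/\rho$ and $v=g^\rho w$ be its initial and final unit vectors. For each leaf $L$, the map $(x,y)\colon TL\to L\times L$ is a local diffeomorphism by the Cartan--Hadamard theorem. So a leafwise vector field on $TF$ is specified by prescribing $\dot x$ and $\dot y$.

Fix $\lambda\ge9$ and a smooth function $\chi\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,\lambda-1]$ and $1$ on $[\lambda,\infty)$. We lift $X_j$ to $TF$ by
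\[
\dot x=X_j(x),\qquad \dot y=\chi(\rho)\,\langle X_j(x),w\rangle\,v,
\]
where $\dot y=0$ for $u=0$. The first variation formula gives $\dot\rho=(\chi(\rho)-1)\langle X_j(x),w\rangle$ for $u\ne0$. Hence the compact disc bundle $D=\{\rho\le\lambda\}$ is preserved, and the lifted fields make $p\colon D\to M$ an $M$-space. Along each flow line $\rho$ is $1$-Lipschitz, and $y$ is constant as long as $\rho\le\lambda-1$.

\begin{lemma}\label{lem:focal}
Let $f\colon S\to\IR$ be continuous and $\eta$-Lipschitz along the geodesic flow, where $\eta>0$. There is $\rho_0>0$, independent of $\lambda$, with the following property. If $|t|\le1$ and $\rho\ge\rho_0$ on the flow line from $u\in D$ to $\Phi^j_tu$, then
\[
|f(v(\Phi^j_tu))-f(v(u))|\le2\eta.
\]
\end{lemma}

\begin{proof}
The flow line is a variation through geodesics. Let $J$ be the normal component of the corresponding Jacobi field, parametrized by arc length. Then $|J(0)|\le1$, and $J(\rho)=0$ because $\dot y$ is a multiple of $v$. In nonpositive curvature $|J|$ is convex, so $|J'(\rho)|\le1/\rho$.

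The covariant derivative of $v(t)=v(\Phi^j_tu)$ is $J'(\rho)$. Its foot point moves with velocity $\dot\theta\, v$, where $\dot\theta=\chi(\rho)\langle X_j,w\rangle$ and $\theta(0)=0$. Thus the velocity of $v(t)$ is $\dot\theta$ times the geodesic vector field, plus a vertical vector of norm at most $1/\rho_0$. Also $|\theta(t)|\le1$.

Let $\kappa$ bound the leafwise differentials of the maps $g^s$, $|s|\le1$, in the Sasaki metric. The curve $\bar v(t)=g^{-\theta(t)}v(t)$ starts at $v(0)$ and has speed at most $\kappa/\rho_0$. Since $S$ is compact, $|f(\bar v(t))-f(v(0))|\le\eta$ once $\rho_0$ is large enough. Moreover $|f(v(t))-f(\bar v(t))|\le\eta$.
\end{proof}

\subsection{Gaining control}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Since $Q\to M$ is a surjective local homeomorphism, there are continuous functions $h_1,\dots,h_b\colon M\to[0,1]$ with $\max_lh_l=1$ such that $Q$ has a section over each set $\{h_l>0\}$. Put $N=b+11(k+1)$.

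Given $\epsilon$, let the $f_i$ be the functions of Theorem~\ref{thm:cover} for $\epsilon/3$. Let $\rho_0$ satisfy Lemma~\ref{lem:focal} for all of them, with $\eta=\epsilon/3$. Choose $\lambda\ge9$ such that $3/\lambda\le\epsilon/3$ and $\lambda/3-2\ge\rho_0$. Let $\psi$ be $0$ on $[0,\lambda/3]$, be $1$ on $[2\lambda/3,\lambda]$, and be affine in between. On $D$ consider the $N$ continuous functions
\[
\psi(\rho)\,f_i(v)\qquad\text{and}\qquad(1-\psi(\rho))\,h_l(y).
\]
Their maximum is at least $\max\{\psi,1-\psi\}\ge1/2$, which is condition (a).

For (b), consider a flow line of duration at most $1$. Along it $\psi(\rho)$ changes by at most $3/\lambda\le\epsilon/3$. If $\psi(\rho)$ is nonzero somewhere on it, then $\rho\ge\rho_0$ throughout, and $f_i(v)$ changes by at most $2\epsilon/3$. If $1-\psi(\rho)$ is nonzero somewhere on it, then $\rho\le\lambda-1$ throughout, and $h_l(y)$ is constant.

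For (c), note that $y=\pi(v)$. So the map $y\colon D\to M$ lifts to $Q$ over the set where any one of our functions is positive. Lifting the geodesics $s\mapsto\exp(su)$ backwards from $s=1$ to $s=0$ turns this into a continuous lift of $p$.
\end{proof}

\section{A foliated control theorem}

In this section $M$ is any foliated space and $Q$ is any leafwise covering.

\begin{theorem}[Foliated Control Theorem]\label{fct}
Suppose that for some $N$ there are $(N,\epsilon)$-transfer bundles for $Q$ for all $\epsilon>0$. Then $E_Q(Y)=0$ for every $M$-space $Y$.
\end{theorem}

\subsection{The space at infinity}
For each $n\ge1$ choose an $(N,1/n)$-transfer bundle $p_n\colon D_n\to M$. Put $W=\coprod_nD_n$ and
\[
\Lambda=\{a\in[0,1]^N\mid\max_ia_i\ge1/2\}.
\]
The projections and the functions $\varphi_i$ combine to maps $p\colon W\to M$ and $\varphi\colon W\to\Lambda$. Let $W\cup\{\infty\}$ be the one-point compactification, and define
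\[
\widehat D=\{(z,p(z),\varphi(z))\mid z\in W\}\ \cup\ \bigl(\{\infty\}\times M\times\Lambda\bigr).
\]
This is a closed subset of $(W\cup\{\infty\})\times M\times\Lambda$, so it is compact and metrizable. It is the union of the open subset $W$ and the closed subset $C=M\times\Lambda$. By the sum theorem it has finite dimension. Let the flows act on $C$ through the factor $M$.

\begin{lemma}
With these flows, the projection $\hat p\colon\widehat D\to M$ is an $M$-space.
\end{lemma}

\begin{proof}
We have to check continuity along $C$. Let $t_\nu\to t$, and let $z_\nu\in D_{n_\nu}$ converge to $(x,a)\in C$. Then $n_\nu\to\infty$ and $p(\Phi^j_{t_\nu}z_\nu)=\Phi^j_{t_\nu}p(z_\nu)\to\Phi^j_tx$. By Definition~\ref{def:transfer}(b), each $\varphi_i$ changes by at most $(|t_\nu|+1)/n_\nu$ between $z_\nu$ and $\Phi^j_{t_\nu}z_\nu$. So $\Phi^j_{t_\nu}z_\nu\to(\Phi^j_tx,a)$. For sequences in $C$ there is nothing to prove.
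\end{proof}

Let $U_i\subset\widehat D$ be the open set where the $i$-th coordinate of $\Lambda$ is positive. These sets cover $\widehat D$. The sets $U_i\cap C$ are invariant, and the sets $U_i\cap W$ lift to $Q$.

\subsection{Proof of the Foliated Control Theorem}
Abbreviate $E(U)=E_Q(Y\times_MU)$. Proposition~\ref{formal} holds for $E$, since its hypotheses are stable under base change. For $Z$ equal to $W$, $\widehat D$, $C$ or $D_n$, put
\[
E'(Z)=\colim_\sigma E(U_\sigma\cap Z).
\]
The inclusions give maps $E'(Z)\to E(Z)$. By Proposition~\ref{formal}(\ref{f:loc}) we obtain a map of cofibre sequences
\[
\xymatrix{
E'(W)\ar[r]\ar[d]&E'(\widehat D)\ar[r]\ar[d]&E'(C)\ar[d]\\
E(W)\ar[r]&E(\widehat D)\ar[r]&E(C).
}
\]
The right vertical map is an equivalence by (\ref{f:mv}). By (\ref{f:lift}) we have $E'(W)=0$ and $E'(D_n)=0$. Hence the composite $E'(\widehat D)\to E(\widehat D)\to E(C)$ is an equivalence, and the lower row splits. Using (\ref{f:sum}) we get an equivalence
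\[
\bigoplus_nE(D_n)\ \oplus\ E'(\widehat D)\xrightarrow{\ \simeq\ }E(\widehat D).
\]

Each $D_n$ is open, closed and invariant in $\widehat D$. Consider the map $r_n\colon E(\widehat D)\to E(D_n)$ given by (\ref{f:proper}). On the first summand it is the $n$-th projection. On the second summand it factors through $E'(D_n)=0$. Thus every element of $\pi_*E(\widehat D)$ is killed by $r_n$ for all but finitely many $n$.

Now let $\xi\in\pi_*E(M)$. For large $n$ we find $p_n^*\xi=r_n\hat p^{\,*}\xi=0$. The map $p_n^*$ is injective by (\ref{f:disc}), so $\xi=0$. Therefore $E_Q(Y)=E(M)=0$.
\qed

\medskip
Theorems~\ref{thm:transfer} and~\ref{fct} together prove Theorem~\ref{main}.

\section{From coverings to homology}

In this section the leaves are nonpositively curved and $\calo=R$ is constant.

\subsection{The fundamental group of a leaf}

\begin{proof}[Proof of Corollary~\ref{cor:leaf}]
Let $L$ be a leaf with fundamental group $\Gamma$. Then $L\times_MQ_{\Cyc}=\widetilde L\times_\Gamma I$ for a $\Gamma$-set $I$. Its stabilizers are cyclic, and every cyclic subgroup fixes a point of it. So the realization of the simplicial $\Gamma$-set $I^{\bullet+1}$ is a model for $E\Gamma(\Cyc)$.

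The space $\widetilde L$ is contractible. For any $\Gamma$-set $J$, therefore, $\Loc(\widetilde L\times_\Gamma J)$ is the category of functors from the action groupoid of $J$ to the derived category of $R$, and maps of $\Gamma$-sets act by induction. Its $K$-theory is the value at $J$ of the Davis--L\"uck functor \cite{DL}; compare \cite[Section~1]{BKW}. Thus $E_{Q_{\Cyc}}(L)$ is the cofibre of the assembly map in question. It vanishes by Theorems~\ref{thm:transfer} and~\ref{fct}.
\end{proof}

\subsection{Groupoid homology}
Let $\calg^{(k)}$ be the locally compact Hausdorff space of $k$ composable arrows. Then $Q_0^{k+1}=\calg^{(k)}\times_TQ_0$ is a vector bundle over $\calg^{(k)}$ whose fibres are its leaves. By Lemma~\ref{lem:interval}, applied to one coordinate at a time, $\Loc(Q_0^{k+1})\simeq\Sh(\calg^{(k)})$. Now (K3) gives
\[
\IF(Q_0^{k+1})\simeq\Gamma_c(\calg^{(k)};\IF(R)).
\]
The realization of this simplicial spectrum is what we denote by $H(\calg;\IF(R))$, and $A=A_{Q_0}$. So Corollary~\ref{cor:homology}(1) is Theorem~\ref{main} for $Q=Q_0$.

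\subsection{Homotopy $K$-theory}
From now on $\IF=\KH$. If $\IZ$ acts on a $\IZ$-linear dualizable category $\calc$, then the natural map
\[
\KH(\calc)_{h\IZ}\to\KH(\calc_{h\IZ})\tag{$*$}
\]
is an equivalence. For compactly generated $\calc$ this is the triangle for orbit categories in \cite{Ta}. In general $\calc$ has a functorial strongly continuous embedding into a compactly generated category, with compactly generated quotient \cite{Ef}. The functor $(-)_{h\IZ}\simeq(-)^{h\IZ}$ preserves such sequences, so the general case follows.

\begin{lemma}\label{lem:cyclic}
If an $M$-space $Y$ admits a map of $M$-spaces to some $Q_B$, then $E_{Q_0}(Y)=0$.
\end{lemma}

\begin{proof}
Call an $M$-space \emph{simple} if it is covered by invariant open subsets which lift to $Q_0$. An $M$-space mapping to a simple one is simple. By Proposition~\ref{formal}(\ref{f:sum}), (\ref{f:mv}) and (\ref{f:lift}), $E_{Q_0}$ vanishes on simple spaces.

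Let $V_1\subset B^0$ consist of the units which lie in $B^n$ for some $n\ne0$. This set is open and $\calh_B$-invariant. Let $V_2=B^0\setminus V_1$, and let $Q',Q''\subset Q_B$ be the images of $Q_0|V_1$ and $Q_0|V_2$. Then $Q'$ is open and invariant, with complement $Q''$.

A point $\tau\in V_1$ is periodic under $B$, say with least period $l$. The arrow of $B^l$ at $\tau$ has finite order. It is therefore a unit, because the leaves have torsion free fundamental groups. Since the units are open in $\calg$, the arrows of $B^l$ near $\tau$ are units too. So $\tau$ has an open neighbourhood $V$ such that all arrows of $\calh_B$ between points of $V$ are units. Then $Q_0|V$ embeds in $Q'$ as an invariant open subset. This shows that $Q'$ is simple.

Over $V_2$, each arrow of $\calh_B$ lies in $B^n$ for a unique $n$. This defines a continuous homomorphism to $\IZ$, and only units map to $0$. Hence $(Q_0|V_2\times\IZ)/\calh_B$ is a principal $\IZ$-covering of $Q''$. It is simple, since the sets $Q_0|V_2\times\{n\}$ embed in it as invariant open subsets and cover it.

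Let $Y',Y''\subset Y$ be the preimages of $Q'$ and $Q''$. Then $Y'$ is simple, and $Y''$ has a simple principal $\IZ$-covering $\widetilde Y$. By descent, $\Loc(Y'')\simeq\Loc(\widetilde Y)_{h\IZ}$, and the same holds after taking fibre products with powers of $Q_0$. So $(*)$ gives $E_{Q_0}(Y'')\simeq E_{Q_0}(\widetilde Y)_{h\IZ}=0$. Now apply Proposition~\ref{formal}(\ref{f:loc}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homology}(2)]
Put $Q=Q_{\Cyc}$. By Theorems~\ref{thm:transfer} and~\ref{fct}, $E_Q$ vanishes on $M$ and on every $Q_0^{l+1}$. Realizing the bisimplicial spectrum $\KH(Q^{k+1}\times_MQ_0^{l+1})$ in both orders, we obtain
\[
E_{Q_0}(M)\simeq\colim_{[k]\in\Delta^{\rm op}}E_{Q_0}(Q^{k+1}).
\]
Each $Q^{k+1}$ is a disjoint union of spaces to which Lemma~\ref{lem:cyclic} applies.
\end{proof}

\section{Appendix}

Here we prove the formal statements from Section~2. All our spaces are locally of finite dimension. So their derived categories agree with the categories of sheaves of complexes, equivalences are detected on stalks, and direct images along proper maps preserve colimits and satisfy base change \cite[Sections~7.2 and~7.3]{Lu}. Limits, colimits, and inverse and direct images of $\calo$-modules are computed on the underlying complexes of abelian sheaves.

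\subsection{Horizontal complexes}
The first lemma is standard, compare \cite[2.7.8]{KS}.

\begin{lemma}\label{lem:interval}
Let $V$ be locally compact, metrizable and finite-dimensional. Let $I$ be an open interval or a closed disc, and let $\pr\colon I\times V\to V$ be the projection. Then $\pr^*$ is fully faithful and preserves limits and colimits. If $I$ is an interval, the essential image of $\pr^*$ consists of the complexes whose cohomology sheaves are locally constant on each $I\times\{v\}$.
\end{lemma}

\begin{proof}
First replace $I$ by a nonempty compact convex subset. Proper base change then shows, on stalks, that the unit of $(\pr^*,\pr_*)$ is an equivalence. It also shows that the counit is an equivalence on complexes whose cohomology sheaves are constant on the fibres.

By exhaustion, both statements extend to nonempty convex open subsets $I'\subset I$. In particular $(\pr^*G)(I'\times V')\simeq G(V')$ for every complex $G$ and every open $V'\subset V$. The sets $I'\times V'$ form a base, and limits of sheaves are formed on sections. So $\pr^*$ preserves limits. It preserves colimits because it is a left adjoint.
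\end{proof}

\begin{lemma}\label{lem:dualizable}
Let $U$ be an open subset of an $M$-space $Z$. Then $\Loc(U)$ is closed under limits and colimits in $\Sh(U)$, and it is dualizable.
\end{lemma}

\begin{proof}
Consider the maps $a\colon I\times V\to U$, $a(t,y)=\Phi^j_t(y)$, where $I$ is an open interval and $V\subset U$ is an open set as in Lemma~\ref{lem:interval}. By that lemma, a complex is horizontal if and only if its inverse image under each such $a$ lies in the image of $\pr^*$. The map $a$ is an open embedding, followed by the homeomorphism $(t,y)\mapsto(t,\Phi^j_ty)$ of $\IR\times Z$ and the projection to $Z$. So $a^*$ preserves limits and colimits. The image of $\pr^*$ is presentable and closed under both. Hence $\Loc(U)$ is presentable and closed under limits and colimits. The inclusion has a left adjoint, which exhibits $\Loc(U)$ as a retract of $\Sh(U)$.

It remains to see that $\Sh(U)$ is dualizable. It is generated by the extensions by zero $\calo_V$, with $V$ open, locally compact, separable and metrizable. Write $V=\bigcup_nV_n$ with open sets $V_n$ whose closures in $V$ are compact and contained in $V_{n+1}$. Then $\calo_V=\colim_n\calo_{V_n}$. The transition maps are compact, because sections over a compact Hausdorff subspace commute with colimits. Now use (K2).
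\end{proof}

\begin{lemma}\label{lem:leafwise}
A complex on a leafwise covering of $M$, or on a covering of a leaf, is horizontal if and only if its cohomology sheaves are locally constant on each leaf.
\end{lemma}

\begin{proof}
Orbits lie in leaves, which gives one implication. For the other, suppose after renumbering that $X_1,\dots,X_d$ form a frame at a given point. For $\tau$ in a small transversal through this point,
\[
(t_1,\dots,t_d,\tau)\mapsto\Phi^1_{t_1}\cdots\Phi^d_{t_d}(\tau)
\]
is a foliation chart. By Lemma~\ref{lem:interval}, a horizontal complex on this chart is pulled back from $\{t_1=0\}$. Its restriction to that set is pulled back from $\{t_1=t_2=0\}$, and so on. Thus the complex is pulled back from the transversal.
\end{proof}

\subsection{Proof of Proposition~\ref{formal}}
We argue with the categories $\Loc$ and apply (K1). Each construction below is also carried out after taking the fibre product with $Q^{k+1}$. The functors we need are specified by their right adjoints, which are inverse or direct image functors. These commute with restriction along local homeomorphisms, by the canonical base change equivalences. So all constructions are natural in $U$ and in $[k]$, and they pass to $E_Q$.

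(\ref{f:sum}) Horizontality is a local condition. So the category $\Loc$ of a disjoint or directed union is the limit of the categories of the pieces along the restriction functors. This limit is the colimit along their left adjoints.

(\ref{f:proper}) The functor $f_*$ preserves colimits. Over an orbit segment $I\to U$, the flow identifies $I\times_ZZ'$ with $I\times F$ for a compact fibre $F$. By Lemma~\ref{lem:interval}, a horizontal complex restricts there to the pullback of a complex on $F$. Proper base change now shows that $f_*$ preserves horizontal complexes. Clearly $f^*$ does so too. Thus $f^*\colon\Loc(U)\to\Loc(f^{-1}U)$ is strongly continuous.

(\ref{f:loc}) Let $j\colon U\cap W\to U$ and $i\colon U\cap C\to U$ be the inclusions. Every orbit lies in $W$ or in $C$, so $j_!$, $j^*$, $i^*$ and $i_*$ all preserve horizontal complexes. Hence the left adjoint of $j^*$ on $\Loc$ is the fully faithful functor $j_!$. The kernel of $j^*$ is the image of the fully faithful functor $i_*$. So $i^*$ is the quotient functor.

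(\ref{f:mv}) Let $N=2$. By (\ref{f:loc}), both $E_Q(U_1\cap U_2)\to E_Q(U_1)$ and $E_Q(U_2)\to E_Q(Z)$ have cofibre $E_Q(U_1\setminus U_2)$, and the induced map of cofibres is the identity. This is the claim for $N=2$. The general case follows by induction.

(\ref{f:lift}) A lift is a section of the local homeomorphism $U\times_MQ\to U$. It is an open embedding, and it is admissible by uniqueness of path lifting. It gives the augmented simplicial space $U\times_MQ^{\bullet+1}\to U$ an extra degeneracy by admissible maps. Any functor sends such an object to a colimit diagram.

(\ref{f:disc}) By Lemma~\ref{lem:interval}, applied in local trivializations, $p^*\colon\Loc(Z)\to\Loc(Z')$ preserves limits and colimits, and $\mathrm{id}\to p_*p^*$ is an equivalence. So $p^*$ has a strongly continuous left adjoint $p_\sharp$. The composite $p_\sharp p^*$ is left adjoint to $p_*p^*\simeq\mathrm{id}$. Hence $p_\sharp$ induces a retraction of $p^*$.
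\qed

\end{document}
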